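# Likelihood inference of every order in semiparametric models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the higher-order theory of parametric likelihood holds for a general class of semiparametric models fitted by nonparametric maximum likelihood. The class includes the Cox, proportional odds, transformation and gamma frailty models. The profile likelihood ratio is Bartlett correctable, with error $O(n^{-2})$. A single determinant gives a third-order modified root $R^*$ and a third-order matching prior for the profile sampler. Matching priors of every order exist. For general smooth criterion functions we give a necessary and sufficient condition for each order of accuracy.

## 1. Introduction

Parametric likelihood has three classical refinements: the Bartlett correction [13], the modified signed root [3], and probability matching priors [18]. Much less is known when there is an infinite-dimensional nuisance parameter.

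**Previous results.**

- *General semiparametric models.* Murphy and van der Vaart [15] proved Wilks' theorem. Lee, Kosorok and Fine [14] introduced the profile sampler, whose target is a prior times the profile likelihood. Cheng and Kosorok [5] showed that this posterior is within $O_P(n^{-1/2})$ of normal. Slower nuisance rates are treated in [6], and full posteriors in [19]. These results bound the first-order error but do not remove it. The paper [5] leaves open the construction of objective priors, and the "necessary and sufficient conditions required for third or higher order frequentist inference".
- *The Cox model.* Here the profile likelihood is explicit. Gu [11] obtained a one-term Edgeworth expansion, and Gu and Zheng [12] a Bartlett adjustment for one parameter. Pierce and Bellio [17] gave higher-order methods, justified under progressive Type II censoring.
- *Empirical likelihood.* It is Bartlett correctable [7], and Mukerjee [20] found a third-order data-dependent matching prior for a mean.
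- *General tools.* Mykland [16] related the cumulants of signed roots to Bartlett identities and to large deviations. That link motivates Section 4. Bloznelis and Götze [4] give Edgeworth expansions with error $o(n^{-1})$ for general symmetric statistics.

**What is new.** Theorem 1 establishes all three refinements, and accuracy of every order, without an explicit profile likelihood. To my knowledge this was not known beyond first order even for the proportional odds model, and the results of every order are new for the Cox model. Theorems 2 and 3 answer the two questions from [5] for smooth criteria.

**Scope.** The results hold at each fixed true distribution. They concern root-$n$ nuisance parameters and bounded scores. They do not cover current status data or the Gaussian case-control example of [5].

## 2. Results

Let $X_1,\dots,X_n$ be i.i.d. with law $P$ and empirical measure $P_n$. Write $x=(u,x')$, where $u$ ranges over an open subset of $\mathbb R^p$. All functions are measurable. "W.o.p." means with probability $1-O(n^{-K})$ for every $K$. Statistics that are defined w.o.p. may take any value otherwise.

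### 2.1 The models

The parameters are $\gamma=(\theta,\zeta)$, in a compact Euclidean set $\Theta\times\mathcal Z$, and a nonzero finite measure $\Lambda$ on $[0,\tau]$. The parameter of interest is $\theta\in\mathbb R^d$, and the true $\gamma_0$ is an interior point. Each $x$ determines a counting measure $N_x$ on $[0,\tau]$, of uniformly bounded mass and not depending on $u$. The log-likelihood, of the type studied in [21], is

$$\ell(x;\gamma,\Lambda)=\int\log\Lambda\{t\}\,dN_x(t)+\Psi(x,\gamma,a),\qquad a=\int g(x,\gamma,t)\,d\Lambda(t)\in\mathbb R^q .$$

Put $W_{\gamma,\Lambda,Q}(t)=-\int\Psi_a(x,\gamma,a)\cdot g(x,\gamma,t)\,dQ(x)$ and $W_0=W_{\gamma_0,\Lambda_0,P}$.

**(A1) Smoothness.** Each coordinate of $g$ is a difference of two bounded functions that are nondecreasing in $t$. The function $g$ is $C^\infty$ in $(u,\gamma)$ and $\Psi$ is $C^\infty$ in $(u,\gamma,a)$, with bounded derivatives of every order $\ge0$. For $\Psi$ this is required on a fixed-width neighbourhood of the values of $a$ that arise when $\Lambda[0,\tau]$ ranges over any compact subset of $(0,\infty)$. Also $\inf W_0>0$.

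**(A2) Identifiability.** For bounded $h$ let
$$L(\gamma,h)(x)=\int h\,dN_x+\Psi\Big(x,\gamma,\int ge^hd\Lambda_0\Big)-\Psi\Big(x,\gamma_0,\int g\,d\Lambda_0\Big).$$
Then $P_{\gamma,h}=e^{L(\gamma,h)}P$ is a probability measure, equal to $P$ only if $\gamma=\gamma_0$ and $h=0$ $\Lambda_0$-a.e. The score $\dot L(b,v)$, the derivative of $L$ at $(\gamma_0,0)$ in the direction $(b,v)$, vanishes a.s. only if $b=0$ and $v=0$ $\Lambda_0$-a.e.

**(A3) A priori bound.** There is $C$ such that, w.o.p., for each $\gamma$ the likelihood has a maximizer $\hat\Lambda$ carried by the atoms of $\sum_iN_{X_i}$, with $1/C\le\hat\Lambda[0,\tau]\le C$ and $W_{\gamma,\hat\Lambda,P_n}\ge1/C$.

**(A4) A continuous component.** $P\ge \mathrm{Leb}_B\otimes\mu$ for some open ball $B$ and some measure $\mu(dx')$. For $b\neq0$, $\nabla_u\dot L(b,v)$ is not $(\mathrm{Leb}_B\otimes\mu)$-a.e. zero.

Section 7 verifies all four conditions for transformation and frailty models.

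### 2.2 The main theorem

Let $l_n(\theta)=\sup_{\zeta,\Lambda}\sum_i\ell(X_i;\theta,\zeta,\Lambda)$, with maximizer $\hat\theta$. Define

$$R(\theta)=\Big[-2\int_0^1(1-s)\,\partial^2l_n\big(\hat\theta+s(\theta-\hat\theta)\big)ds\Big]^{1/2}(\hat\theta-\theta).\tag{1}$$

Thus $|R|^2=2\{l_n(\hat\theta)-l_n(\theta)\}$, and for $d=1$, $R$ is the usual signed root.

Now give observation $i$ the weight $w_i$. Following the maximizers as $w$ moves away from $(1,\dots,1)$ defines $l_n(\theta,w)$ and $R(\theta,w)$. Put $w_i=1+v_i-\bar v$, and let $H_j$ be the $n\times n$ Hessian of $R_j$ in $v$ at $v=0$. With $R\cdot H=\sum_jR_jH_j$, define

$$R_j^*=R_j-\frac12\sum_{m\ge1}\frac1m\operatorname{tr}\big[(R\cdot H)^{m-1}H_j\big].$$

For $d=1$ this root and its companion prior are

$$\boxed{R^*=R+\frac{\log\det(I-RH)}{2R},\qquad \pi^*(\theta)=\frac{|\partial_\theta R|}{\sqrt{n\det(I-RH)}}.}\tag{2}$$

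We restrict $\pi^*$ to the window $|\theta-\hat\theta|\le n^{-1/3}$. These formulas need no ancillary statistic, least favourable submodel or censoring model.

For a prior $\pi$, let $q_\alpha$ be the $\alpha$-quantile of the posterior $\Pi\propto\pi e^{l_n}$.

**Theorem 1.** Assume (A1)–(A4), and evaluate $R$ and $R^*$ at $\theta_0$.

(a) There is a constant $b=b(P)$ such that $\Pr\{|R|^2\le(1+b/n)x\}=\Pr(\chi^2_d\le x)+O(n^{-2})$, uniformly in $x$.

(b) Uniformly over convex sets $A$, $\Pr(R^*\in A)=N_d(0,I)(A)+O(n^{-3/2})$. If $A=-A$ the error is $O(n^{-2})$. In particular $|R^*|^2$ is $\chi^2_d$ up to $O(n^{-2})$.

(c) If $d=1$, the prior $\pi^*$ gives $\sup_\alpha|\Pr(\theta_0\le q_\alpha)-\alpha|=O(n^{-3/2})$. Equal-tailed credible intervals have coverage error $O(n^{-2})$.

(d) If $d=1$, then for every $k$ there is a prior with $\sup_\alpha|\Pr(\theta_0\le q_\alpha)-\alpha|=O(n^{-k/2})$. It is computed from finitely many derivatives of $l_n(\theta,w)$, by a rule that does not depend on $P$ or on the model.

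As a check, apply (2) to the empirical likelihood of a mean. Let $y$ be $\theta-\bar X$ in units of the sample standard deviation, and let $g_3,g_4$ be the sample skewness and kurtosis. Expanding gives
$$\log\pi^*=\text{const}-\tfrac12g_3y+\tfrac12\big(2+\tfrac54g_3^2-\tfrac23g_4\big)y^2+O(y^3),$$
which is the prior of [20, eq. (34)].

### 2.3 The necessary and sufficient condition

A *neighbourhood* $\mathcal U$ of $P$ is a set of probability measures defined by finitely many conditions $|Qf_j-Pf_j|<\varepsilon$, with $f_j$ bounded. The notation $Q\to P$ refers to this topology. Each $\mathcal U$ is convex, and $\Pr(P_n\notin\mathcal U)\le Ce^{-cn}$.

Let $\Theta_0$ be a ball around $\theta_0$. A function $F(\theta,Q;x_1,\dots,x_m)$, with $\theta\in\Theta_0$ and $Q\in\mathcal U$, is *smooth* if there are kernels $F_0=F,F_1,F_2,\dots$ with two properties. First, along segments $Q_s=Q+s(Q'-Q)$,
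$$\frac d{ds}F_j(\theta,Q_s;\cdot)=\int F_{j+1}(\theta,Q_s;\cdot,y)\,d(Q'-Q)(y).$$
Second, each $F_j$ has bounded derivatives of every order $\ge 0$ in $\theta$ and in the $u$-coordinates.

Smoothness is preserved by products, smooth composition, $\theta$-differentiation, identification of arguments, and integration against $Q$. We set functionals to zero off $\mathcal U$. We write $F^{(j)}(Q;y_1,\dots,y_j)$ for the derivative in the directions $\delta_{y_i}-Q$. It is symmetric, and has $Q$-mean zero in each $y_i$.

Now let $l_n(\theta,w)$ be any criterion function satisfying the following.

**(S)** There is a smooth $M(\theta,Q)$ such that:

1. $M(\theta,Q)\to M(\theta,P)$ as $Q\to P$, $\partial M(\theta_0,P)=0$, and $J=-\partial^2M(\theta_0,P)$ is positive definite.
2. W.o.p., $l_n(\theta,w)-nM(\theta,n^{-1}\sum w_i\delta_{X_i})$ is constant in $\theta\in\Theta_0$, for all $w$ near $(1,\dots,1)$ with sum $n$.
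3. For each $\delta>0$ there is $c>0$ with $\sup_{|\theta-\theta_0|\ge\delta}l_n(\theta)\le l_n(\theta_0)-cn$ w.o.p.

Since the derivatives are bounded, the convergence in (S1) holds in $C^2$. After shrinking $\Theta_0$ and $\mathcal U$, each $M(\cdot,Q)$ is therefore strongly concave, with a smooth maximizer $\hat\theta(Q)$. Formula (1) applied to $M$ defines a smooth $r(\theta,Q)$, and $R=\sqrt n\,r(\theta,P_n)$ w.o.p. Unless stated otherwise, kernels are evaluated at $(\theta_0,P)$.

**(C)** $P\ge\mathrm{Leb}_B\otimes\mu$, and for $e\ne0$, $\nabla_u(e\cdot r^{(1)})$ is not $(\mathrm{Leb}_B\otimes\mu)$-a.e. zero.

An *adjusted root* is $S=\sqrt n\,s(\theta_0,P_n)$, where $s=r+\sum_{l\ge1}n^{-l}s_l$ is a finite sum with smooth $s_l$.

A prior is *regular* if, w.o.p., its mass is bounded and on the window it equals $\exp\sum_{l\ge0}n^{-l}\psi_l(\theta,P_n)$, a finite sum with smooth $\psi_l$. Every fixed, positive, smooth prior density is regular.

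Finally, let $\mathcal Q=\{Q:|\log dQ/dP|\le\varepsilon\}$ for a small $\varepsilon$, and put
$$\mathcal E(\lambda)=\sup_{Q\in\mathcal Q}\{\lambda\cdot r(\theta_0,Q)-\mathrm{KL}(Q|P)\}.$$
The proof of Lemma 7 shows that $\mathcal E$ does not depend on $\varepsilon$ for small $\lambda$.

**Theorem 2.** Assume (S) and (C), with $d=1$. For each integer $k\ge1$ the following are equivalent.

(i) $\mathcal E(\lambda)=\lambda^2/2+O(|\lambda|^{k+2})$ as $\lambda\to0$.

(ii) Some adjusted root has $\sup_x|\Pr(S\le x)-\Phi(x)|=O(n^{-k/2})$.

(iii) Some regular prior has $\sup_\alpha|\Pr(\theta_0\le q_\alpha)-\alpha|=O(n^{-k/2})$.

The root and the prior can be computed from the data as in Theorem 1(d).

The next result is the semiparametric Welch–Peers equation. Let $J(Q)=-\partial^2M(\hat\theta(Q),Q)$, and let $\tilde\ell=(\partial M)^{(1)}$, which for a likelihood is the efficient score. Let $\beta=\frac12P(\partial M)^{(2)}(X,X)$ be the asymptotic bias of the profile score.

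**Theorem 3.** In the setting of Theorem 2, assume (i) with $k=2$. For a fixed positive smooth prior $\pi$, and $z_\alpha=\Phi^{-1}(\alpha)$,
$$\Pr(\theta_0\le q_\alpha)=\alpha+\frac{\phi(z_\alpha)}{\sqrt{nJ}}\Big[(\log\pi)'(\theta_0)+\beta-\frac{P(\tilde\ell J^{(1)})}{2J}\Big]+O(n^{-1}).$$
There are Cox models, with known covariate and censoring laws, in which no such prior makes the bracket vanish for all baseline hazards.

So with a fixed prior, as in [5], the one-sided coverage error is in general of exact order $n^{-1/2}$. Dependence on the data in Theorem 1 is necessary.

Theorem 1 is linked to the general theory by an exact identity.

**Proposition 4.** (A1)–(A3) imply (S), and $\mathcal E(\lambda)=|\lambda|^2/2$ for all small $\lambda$. With (A4), condition (C) also holds.

## 3. Edgeworth expansions of every order

**Lemma 5.** For smooth $F$ with $m$ sample arguments,
$$E\int F(P_n;\cdot)\,d(P_n-P)^{\otimes m}=O(n^{-m/2}).$$
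Consequently, if $T$ is the degree-$D$ Taylor polynomial at $P$ of a smooth functional $F(Q)$, then $F(P_n)-T(P_n)=O(n^{-(D+1)/2})$ in every $L^p$, $p<\infty$.

*Proof.* The expectation equals $n^{-m}\sum_{i_1,\dots,i_m}E\bar F(P_n;X_{i_1},\dots,X_{i_m})$, where $\bar F$ is $F$ centred under $P$ in each sample argument. Fix a tuple, and suppose that exactly $j$ indices occur only once in it.

For a subset $A$ of these indices, form $P_n^A$ by replacing $X_i$, $i\in A$, with independent copies. If $A\ne\emptyset$, then $E\bar F(P_n^A;X_{i_1},\dots,X_{i_m})=0$. So the term equals
$$E\sum_A(-1)^{|A|}\bar F(P_n^A;X_{i_1},\dots,X_{i_m}).$$
This is a mixed difference of order $j$. It is $O(n^{-j})$ when all $P_n^A$ lie in $\mathcal U$, which fails with exponentially small probability. There are $O(n^{(m+j)/2})$ such tuples, and the first claim follows.

Apply it to even powers of the integral form of the Taylor remainder to get the second. ∎

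We use the following bound of Féray, Méliot and Nikeghbali [9, Ch. 9]. Let $Y$ be a sum of $N$ variables bounded by $A$, with a dependency graph whose degrees are less than $\Delta$. Then its cumulants satisfy $|\kappa_j(Y)|\le j^{j-2}(2\Delta)^{j-1}NA^j$.

For $Y=n\int h\,dP_n^{\otimes D}$ with $h$ bounded, take $N=n^D$, $\Delta=D^2n^{D-1}$ and $A=n^{1-D}\|h\|_\infty$. This gives

$$|\kappa_j(Y)|\le n\,j!\,C^j\qquad(j\ge1).\tag{3}$$

Let $S$ be an adjusted root. Replace $r$ and the $s_l$ by their Taylor polynomials of a large degree $D$. This gives $\tilde S=\sqrt n\int h_n\,dP_n^{\otimes D}$, where $h_n$ is a polynomial in $1/n$. By Lemma 5, $|S-\tilde S|\le n^{-(D-1)/2}$ w.o.p.

Counting index patterns shows that the moments of $\tilde S/\sqrt n$ are polynomials in $1/n$. Together with (3), this gives finite expansions

$$\kappa_j(e\cdot\tilde S)=\sum_{l\ge0}\kappa_{jl}(e)\,n^{-(j+2l-2)/2}.\tag{4}$$

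Each $\kappa_{jl}$ is a homogeneous polynomial of degree $j$ in $e$. Its coefficients are finite sums of $P$-integrals of products of kernels. We have $\kappa_{10}=0$ and $\kappa_{20}(e)=e^T\Sigma e$, where $\Sigma=\operatorname{Cov}r^{(1)}(X)$.

**Proposition 6.** Assume (S) and (C). For every $K$, uniformly over convex $A$,
$$\Pr(S\in A)=\int_A\phi_\Sigma\Big(1+\sum_{1\le m<K}n^{-m/2}p_m\Big)+O(n^{-K/2}).$$
Here $p_m$ is a polynomial with the parity of $m$. Moreover:

- If $\kappa_{j0}\equiv0$ for $3\le j\le m+2$, then $\deg p_m\le m$.
- If $j\ge3$ is the first index with $\kappa_{j0}\not\equiv0$, then $\deg p_{j-2}=j$.

*Proof.* Condition (C) makes $\Sigma$ positive definite.

*Low frequencies.* By (3), the cumulant series for $\log Ee^{it\cdot\tilde S}$ converges geometrically for $|t|\le c\sqrt n$. For $|t|\le n^{1/7}$, truncating and exponentiating gives
$$Ee^{it\cdot\tilde S}=e^{-t^T\Sigma t/2}\Big[1+\sum_{1\le m<K}n^{-m/2}\tilde p_m(it)+O\big(n^{-K/2}(1+|t|)^{3K}\big)\Big].$$
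Fourier inversion defines $p_m$, which has the same degree and parity as $\tilde p_m$. A term of (4) has degree $j$ and order $n^{-m/2}$, where $m=j+2l-2$. Thus $j\equiv m \pmod 2$, and $j\le m$ unless $l=0$. This proves the statements about parity and degree.

*High frequencies.* We split off the continuous component and integrate by parts, a device used in [2]. By (C), there is a function $0\le\eta\in C_c^\infty(B)$ such that
$$\int\eta\,|\nabla_u(e\cdot r^{(1)})|^2du\,d\mu\ge3c>0\quad\text{for all unit vectors }e.$$
Fix $e$, and put $Y=e\cdot\tilde S$ and $v=\eta\nabla_u(e\cdot r^{(1)})$. Attach marks $\chi_i\in\{0,1\}$ so that the pairs $(X_i,\chi_i)$ are i.i.d. with $\Pr(X_i\in dx,\chi_i=1)=1_B\,du\,\mu(dx')$. Define
$$V=n^{-1/2}\sum_i\chi_i\,v(X_i)\cdot\nabla_{u_i},\qquad \Xi=n^{-1/2}\sum_i\chi_i\operatorname{div}_uv(X_i).$$
Integration by parts gives $E[(V+\Xi)G]=0$ for $G$ bounded with bounded $u$-derivatives.

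The variable $\Xi$ is a normalized sum of bounded centred i.i.d. terms, so its moments are bounded. For $j\ge1$, both $V^j\Xi$ and $V^jY$ are bounded uniformly in $n$, because each summand involves at most $D$ observations.

Also, $VY$ is a V-statistic with bounded kernel and mean at least $3c-O(1/n)$. The bounded differences inequality gives $\Pr(VY<2c)\le Ce^{-c'n}$.

Let $G_0=\omega(VY)$, where $\omega$ is smooth, equal to $0$ below $c$ and equal to $1$ above $2c$. Put $G_{j+1}=(V+\Xi)(G_j/VY)$. Then $E[e^{isY}G_j]=(i/s)E[e^{isY}G_{j+1}]$. Each $G_j$ is a polynomial in $\Xi$ with bounded coefficients. Hence, for every $j$,
$$|Ee^{it\cdot\tilde S}|\le C_j|t|^{-j}+Ce^{-c'n}.$$

*Inversion.* Let $S'=\tilde S+n^{-K}Z$, with $Z$ an independent standard normal vector. By the two bounds, the density of $S'$ is uniformly within $O(n^{-K/2})$ of the Edgeworth density. Both have negligible mass outside the ball of radius $n^{1/(2d)}$. Their total variation distance is therefore $O(n^{-(K-1)/2})$.

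For large $D$ we have $|S-S'|\le n^{1-K}$ w.o.p. The $\delta$-neighbourhood of the boundary of a convex set has Gaussian measure $O(\delta)$. By Cauchy–Schwarz its Edgeworth measure is $O(\delta^{1/2})$. This proves the expansion with error $O(n^{-(K-1)/2})$. Now replace $K$ by $K+1$. ∎

## 4. Leading cumulants and entropy

**Lemma 7.** For every adjusted root and unit vector $e$, as $\lambda\to0$,
$$\sum_{j\ge1}\kappa_{j0}(e)\lambda^j/j!=\mathcal E(\lambda e)+O(|\lambda|^{D+2}).$$

*Proof.* Let $F$ be a smooth real functional. For small $\lambda$, the map
$$Q\mapsto \frac{e^{\lambda F^{(1)}(Q;\cdot)}}{Pe^{\lambda F^{(1)}(Q;\cdot)}}\,P$$
is a contraction of $\mathcal Q$ in total variation. Its fixed point $Q_\lambda$ satisfies

$$\log dQ_\lambda/dP=\lambda F^{(1)}(Q_\lambda;\cdot)+\mathrm{KL}(Q_\lambda|P)=O(\lambda).\tag{5}$$

Put $\mathcal E_F(\lambda)=\lambda F(Q_\lambda)-\mathrm{KL}(Q_\lambda|P)$. For $Q\in\mathcal Q$, Taylor's formula and (5) give
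$$\lambda F(Q)-\mathrm{KL}(Q|P)=\mathcal E_F(\lambda)-\mathrm{KL}(Q|Q_\lambda)+O(|\lambda|\,\|Q-Q_\lambda\|_{TV}^2).$$
By Pinsker's inequality, $Q_\lambda$ maximizes the left side.

Let $T$ be the degree-$D$ Taylor polynomial of $e\cdot r$. The maximizers for $T$ and for $e\cdot r$ are both within $O(\lambda)$ of $P$. Hence $\mathcal E_T(\lambda)=\mathcal E(\lambda e)+O(|\lambda|^{D+2})$.

Now take $F=T$ and change measure using (5):
$$E_Pe^{n\lambda T(P_n)}=e^{n\mathcal E_T(\lambda)}E_{Q_\lambda}e^{\lambda Y},\qquad Y=n\{T(P_n)-T(Q_\lambda)-P_nT^{(1)}(Q_\lambda;\cdot)\}.$$
Under $Q_\lambda$, the variable $Y$ satisfies (3), with $C$ independent of $\lambda$. Each fixed cumulant of $Y$ is $O(1)$, by Lemma 5 applied at $Q_\lambda$. Dominated convergence in the cumulant series gives $n^{-1}\log E_{Q_\lambda}e^{\lambda Y}\to0$ for small $\lambda$.

Since $\sqrt n\,e\cdot\tilde S-nT(P_n)$ is bounded, $n^{-1}\log Ee^{\lambda\sqrt n\,e\cdot\tilde S}\to\mathcal E_T(\lambda)$. By (3) and (4), the same limit equals $\sum_j\kappa_{j0}(e)\lambda^j/j!$. ∎

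Taking $D\ge k$, we conclude that for every adjusted root

$$\mathcal E(\lambda)=\tfrac12|\lambda|^2+O(|\lambda|^{k+2})\iff\Sigma=I\ \text{ and }\ \kappa_{j0}\equiv0\ \ (3\le j\le k+1).\tag{6}$$

## 5. Proofs of Theorems 1–3

The next lemma relates priors to roots. Its second half uses the idea of the prior implied by a confidence distribution [8, 10].

**Lemma 8.** Let $d=1$, assume (S), and fix $K$. For every regular prior there is an adjusted root such that

$$\Pi(\theta>\theta_0)=\Phi(S)+O(n^{-K})\quad\text{w.o.p.}\tag{7}$$

Its first coefficient is determined by

$$rs_1=\log|\partial_\theta r|-\psi_0+c(Q),\tag{8}$$

where $c(Q)$ makes the right side vanish at $\hat\theta(Q)$. Conversely, for every adjusted root there is a regular prior satisfying (7).

*Proof.* By strong concavity, $\partial_\theta r$ is negative and bounded away from zero. Consider the relation

$$\log|\partial_\theta s|-\tfrac n2(s^2-r^2)=\sum_ln^{-l}\psi_l-c_n(Q)+O(n^{-K}).\tag{9}$$

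Given $s$, expand the left side in powers of $1/n$ to define the $\psi_l$, and set the prior to zero outside the window.

Given the $\psi_l$, the coefficient of $n^{1-l}$ in (9) reads $rs_l=G_l+c_l(Q)$. Here $G_l$ is smooth and is determined by $\psi_{l-1}$ and $s_1,\dots,s_{l-1}$. Choose $c_l=-G_l(\hat\theta(Q),Q)$. Then $s_l$ is smooth, because $r$ has a simple zero at $\hat\theta(Q)$. The case $l=1$ is (8).

Under (9), the posterior density on the window is proportional to $e^{-ns^2/2}|\partial_\theta s|\,(1+O(n^{-K}))$. By (S), the posterior mass outside the window is $O(e^{-cn^{1/3}})$. At the ends of the window, $\sqrt n|s|\ge cn^{1/6}$. Finally, $\theta_0$ lies in the window w.o.p., by Lemma 5. Integration gives (7). ∎

By (7) and Proposition 6, with $K$ as large as we please,

$$\Pr(\theta_0\le q_\alpha)=\Pr(S\ge-z_\alpha)+O(n^{-K/2})\quad\text{uniformly in }\alpha.\tag{10}$$

For the uniformity, note again that a set of Gaussian measure $\delta$ has Edgeworth measure $O(\delta^{1/2})$ when $\Sigma=1$. When $\Sigma\neq1$ we need (10) only for fixed $\alpha$, where it is immediate.

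### Proof of Theorem 2

If $\Sigma\ne1$, all three statements fail. So let $\Sigma=1$. Then (ii) and (iii) are equivalent by (10).

If (i) fails, (6) gives a first index $3\le j\le k+1$ with $\kappa_{j0}\ne0$. Then $p_{j-2}\ne0$ for every adjusted root, so (ii) fails.

Assume (i). Start from $S=R$, and suppose that $p_1=\dots=p_{m-1}=0$ for some $m<k$. By Proposition 6,
$$\Pr(S\le x)=\Phi(x)+n^{-m/2}f(x;P)\phi(x)+O(n^{-(m+1)/2}),$$
where the polynomial $f$ has degree at most $m-1$ and the parity of $m-1$.

The coefficients of $f$ are universal expressions in the $\kappa_{jl}$ with $l\ge1$. Replacing $(\theta_0,P)$ by $(\hat\theta(Q),Q)$ in them defines a polynomial $f(x;Q)$ with smooth coefficients. At $Q=P_n$, integrals become finite sums and kernels become derivatives in the case weights. So $f(x;P_n)$ is computed from the data alone.

Put $S'=S+n^{-m/2}f(R;P_n)$. This is again an adjusted root. Indeed, $n^{-m/2}R^i=\sqrt n\,n^{-(m+1-i)/2}r^i$, and $(m+1-i)/2$ is a positive integer for each power $i$ that occurs.

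By Lemma 5, w.o.p. $|S|\le n^\delta$, for any fixed $\delta>0$, and
$$S'=S+n^{-m/2}f(S;P)+O(n^{-m/2-1/4}).$$
Inverting this relation gives $\Pr(S'\le x)=\Phi(x)+o(n^{-m/2})$ for each $x$. So $S'$ has $p_1=\dots=p_m=0$. Induction proves (ii), and (9) gives the prior. ∎

### Proof of Theorem 1

By Proposition 4 and (6), $\Sigma=I$ and $\kappa_{j0}\equiv0$ for $3\le j\le D+1$. Part (d) follows from Theorem 2.

**(a)** The odd polynomials $p_1$ and $p_3$ integrate to zero over centred balls. The polynomial $p_2$ is even, has degree at most two, and has Gaussian mean zero. Its spherical average is therefore $\frac b2(|x|^2-d)$ for some $b$. This is also the $n^{-1}$ term of the density of $N_d(0,(1+b/n)I)$.

**(b)** The entries of $H$ are $n^{-3/2}r^{(2)}(\theta,P_n;X_i,X_j)$. Hence $R^*=\sqrt n\,(r+s_1/n)(\theta,P_n)$, where
$$s_1=-\frac12\sum_{m\ge1}\frac1m\int r^{(2)}(x_1,x_2)\prod_{i=2}^m r\cdot r^{(2)}(x_i,x_{i+1})\,dQ^{\otimes m},\qquad x_{m+1}=x_1,$$
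and everything is evaluated at $(\theta,Q)$. Shrink the neighbourhoods so that $|r|\sup|r^{(2)}|\le\frac12$. Then the series converges with all its derivatives, so $R^*$ is an adjusted root.

We show that $\kappa_{11}=\kappa_{21}=0$. Fix a unit vector $e$ and put $f_j=e\cdot r^{(j)}$. Then
$$e\cdot r(P_n)=P_nf_1+\tfrac12P_n^{\otimes2}f_2+\tfrac16P_n^{\otimes3}f_3+\cdots.$$
Let $X,X'$ be independent with law $P$. Since the kernels are centred,
$$\kappa_{11}=\tfrac12Ef_2(X,X)+e\cdot s_1(P)=0,$$
$$\kappa_{21}=E[f_1(X)f_2(X,X)]+E[f_1(X)f_3(X,X',X')]+\tfrac12Ef_2(X,X')^2+2P[f_1\,e\cdot s_1^{(1)}].$$

The last term is the derivative of $2e\cdot s_1$ in the direction $f_1P$. We compute it from the series.

- In this direction $f_2(x,y)$ has derivative $\int\{f_3(x,y,z)-f_2(x,z)-f_2(z,y)\}f_1(z)\,dP(z)$. The two $f_2$ terms vanish when $x=y$ is integrated against $P$. So the term $m=1$ contributes $-E[f_1(X)f_2(X,X)]-E[f_1(X)f_3(X,X',X')]$.
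- The functional $r$ vanishes at $P$ and has derivative $\Sigma e=e$. So the term $m=2$ contributes $-\frac12Ef_2(X,X')^2$.
- The terms with $m\ge3$ are $O(|r|^2)$ and contribute nothing.

Thus $\kappa_{21}=0$, and so $p_1=p_2=0$. Since $p_3$ is odd, (b) follows.

**(c)** By (2), $\pi^*$ is regular with $\psi_0=\log|\partial_\theta r|-rs_1$. By (8), its adjusted root has the same $s_1$ as $R^*$. Later coefficients do not affect $\kappa_{11}$ or $\kappa_{21}$. Now apply (10), and use the oddness of $p_3$ for equal-tailed intervals. ∎

**Remark (discrete covariates).** Without (A4), part (b) still holds for $\sqrt{1-\epsilon_n^2}\,R^*+\epsilon_nZ$, where $\epsilon_n=n^{-1/2}\log n$ and $Z$ is an independent standard normal vector. Indeed, (3) gives Gaussian decay of the characteristic function for $n^{1/7}\le|t|\le c\sqrt n$, and the added noise controls all higher frequencies.

### Proof of Theorem 3

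Since $\kappa_{30}=0$, (10) gives coverage $\alpha+n^{-1/2}\phi(z_\alpha)\kappa_{11}+O(n^{-1})$, with $\kappa_{11}=\frac12Pr^{(2)}(X,X)+s_1$.

Let $U$, $-I$ and $M_3$ be the first three $\theta$-derivatives of $M$ at $(\theta_0,Q)$. Then
$$r=UI^{-1/2}+\tfrac16M_3I^{-5/2}U^2+O(U^3),\qquad J(Q)=I-M_3U/I+O(U^2).$$
Since $\Sigma=1$, we have $P\tilde\ell^2=J$. Hence $P(\tilde\ell I^{(1)})=P(\tilde\ell J^{(1)})+M_3$, and
$$\tfrac12Pr^{(2)}(X,X)=J^{-1/2}\Big[\beta-\frac{P(\tilde\ell J^{(1)})}{2J}-\frac{M_3}{3J}\Big].$$
Differentiating (8) at $\theta_0$ gives $s_1=J^{-1/2}[(\log\pi)'(\theta_0)+M_3/(3J)]$. Adding the two proves the formula.

Now consider the Cox model with $\theta_0=0$ and censoring only at $\tau$. Let the covariate $Z$ be as in Section 7, with $EZ=0$, $EZ^2=1$ and $EZ^3\neq0$. Put $T=\Lambda_0[0,\tau]$.

The partial likelihood score has mean zero, so $\beta=0$ by Lemma 5. The efficient score is $Z(\delta-\Lambda_0(Y))$, which is the score of the submodel with $\Lambda_0$ fixed. Along that submodel,
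$$J=\int_0^TE\big[Z^2\exp(\theta Z-se^{\theta Z})\big]ds+O(\theta^2)=1-e^{-T}+\theta\,Te^{-T}EZ^3+O(\theta^2).$$
So the bracket vanishes only if $(\log\pi)'(0)=T\,EZ^3/\{2(e^T-1)\}$. This holds for at most one $T$. ∎

## 6. Proof of Proposition 4

Put $\nu_Q=\int N_x\,dQ(x)$. Let $\mathbb B$ be the space of bounded Borel functions on $[0,\tau]$. Let $BV$ be the subspace of functions of bounded variation, with its usual norm. We use three facts.

- **(U1)** As $Q\to P$, $\nu_Qv\to\nu_Pv$ uniformly over bounded subsets of $BV$.
- **(U2)** As $Q\to P$, $Q[\varphi\cdot g(\cdot,\gamma,t)]\to P[\varphi\cdot g(\cdot,\gamma,t)]$, uniformly in $t$ and over any family of $\varphi$ that is totally bounded in the supremum norm.
- **(U3)** For $v$ in a bounded subset of $BV$, the functions $x\mapsto\int g(x,\gamma,t)v(t)\,d\nu_P(t)$ form such a family.

The first two follow from the Glivenko–Cantelli bracketing argument for families monotone in $t$. The third holds because, by Helly's theorem, bounded subsets of $BV$ are relatively compact in $L^1(\nu_P)$.

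**Step 1: the information operator.** Differentiating $Pe^L=1$ once gives $\nu_P=W_0\Lambda_0$. Differentiating twice shows that minus the Hessian of $PL$ at $(\gamma_0,0)$ is the quadratic form $P\dot L(b,v)^2$.

Let $\mathcal I$ be the operator of this form on $\mathbb R^{\dim\gamma}\times L^2(\Lambda_0)$. It is the sum of $(b,v)\mapsto(b,W_0v)$ and a compact operator with bounded kernel, which maps $L^2$ into $L^\infty$. Its null vectors are therefore bounded, and so vanish by (A2).

By the Fredholm alternative, $\mathcal I$ is coercive. Its $h$-block and its $(\zeta,h)$-block are then invertible on $L^2$. By the mapping property just noted, they are also invertible on $L^\infty$.

**Step 2: solving the likelihood equation for all $Q\in\mathcal U$.** The equation for $\Lambda$ is $\Lambda=\nu_Q/W$, where
$$W=\Gamma(\gamma,W,Q):=W_{\gamma,\nu_Q/W,Q}.$$
Near $(\gamma_0,W_0)$ the map $\Gamma$ is $C^\infty$ in $\gamma$, in $W\in\mathbb B$, and in $Q$ for the total variation norm. The bounds are uniform over $\mathcal U$. Its derivative in $W$ is
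$$(\mathcal Kv)(t)=\int Q\big[g(\cdot,\gamma,t)^T\Psi_{aa}\,g(\cdot,\gamma,s)\big]\,\frac{v(s)}{W(s)^2}\,d\nu_Q(s).$$
This operator is uniformly bounded from $\mathbb B$ to $BV$. Let $\mathcal K_0$ be its value at $(\gamma_0,W_0,P)$. By (U1)–(U3), as $(\gamma,W,Q)\to(\gamma_0,W_0,P)$,

$$\|\Gamma-W_0\|_\infty\to0,\qquad\|\mathcal K-\mathcal K_0\|_{BV\to\mathbb B}\to0.\tag{11}$$

The map $v\mapsto(I-\mathcal K_0)(W_0v)$ is the $h$-block of $\mathcal I$, and $\mathcal K_0$ ignores $\Lambda_0$-null sets. So $A=(I-\mathcal K_0)^{-1}$ exists on $\mathbb B$. Since $A=I+\mathcal K_0A$, it is also bounded on $BV$.

The Newton map $\mathcal N(W)=W-A(W-\Gamma(\gamma,W,Q))$ has derivative $A(\mathcal K-\mathcal K_0)$. This is bounded, but need not be small. However, a product of two such derivatives factors through $BV$, so it is small on $\mathbb B$ by (11). This is the idea of collectively compact approximation [1].

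It follows that, for $(\gamma,Q)$ near $(\gamma_0,P)$, the map $\mathcal N\circ\mathcal N$ is a $\frac12$-contraction of a fixed small ball around $W_0$. Its fixed point $W(\gamma,Q)$ satisfies

$$\|W(\gamma,Q)-W'\|_\infty\le C\|\Gamma(\gamma,W',Q)-W'\|_\infty\tag{12}$$

for every $W'$ in the ball. Taking $W'=W_0$ shows that $W(\gamma,Q)\to W_0$. Its image under $\mathcal N$ thus lies in the ball, and by uniqueness equals $W(\gamma,Q)$. So $W(\gamma,Q)$ is the unique solution of $W=\Gamma$ in the ball. Taking $W'=W(\gamma,P)\in BV$ in (12) shows that $W(\gamma,Q)\to W(\gamma,P)$ as $Q\to P$.

We have $A(I-\mathcal K)=I-A(\mathcal K-\mathcal K_0)$, and the last operator has a small square. So $(I-\mathcal K)^{-1}$ is uniformly bounded. By the implicit function theorem, $W(\gamma,Q)$ has uniformly bounded derivatives of every order.

These derivatives are given by kernels. Indeed, $\mathcal K$ has a bounded kernel with respect to $\nu_Q$, and by Fredholm's formula so does $(I-\mathcal K)^{-1}-I$. Repeated differentiation of $W=\Gamma$ expresses each derivative through derivatives of $g$ and $\Psi$, powers of $1/W$, integrations and $(I-\mathcal K)^{-1}$. A direction $Q'-Q$ enters only through integration of a sample argument. Fubini's theorem gives the kernels. They have bounded $u$-derivatives by (A1), because $N_x$ does not depend on $u$.

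Define
$$\bar\ell(\gamma,W,Q)=-\nu_Q\log W+Q\Psi\Big(\cdot,\gamma,\int \frac gW\,d\nu_Q\Big),\qquad\tilde M(\gamma,Q)=\bar\ell(\gamma,W(\gamma,Q),Q).$$
Then $\tilde M$ is smooth, and $\tilde M(\gamma,Q)\to\tilde M(\gamma,P)$ as $Q\to P$. For finitely supported $Q$, $\bar\ell$ is the average log-likelihood at $\Lambda=\nu_Q/W$, up to a term depending only on $Q$.

**Step 3: a variational formula.** Consider the Hessian of $QL$ in $(\gamma,h)$ as a form on $\mathbb R^{\dim\gamma}\times L^2(\Lambda_0)$. It is continuous in $\gamma$, in $h\in L^\infty$, and in $Q$ for total variation. By Step 1, if $\varepsilon$ is small, $QL$ is strongly concave on a fixed supremum-norm neighbourhood $\mathcal B$ of $(\gamma_0,0)$, for all $Q\in\mathcal Q$.

For $Q\in\mathcal Q$ we have $\nu_Q/W(\gamma,Q)=e^h\Lambda_0$, where
$$h=\log(d\nu_Q/d\nu_P)+\log\{W_0/W(\gamma,Q)\}.$$
This $h$ is uniformly small, and it is a critical point of $QL(\gamma,\cdot)$. Hence, for $\gamma$ near $\gamma_0$,

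$$\tilde M(\gamma,Q)=\max_{h:(\gamma,h)\in\mathcal B}QL(\gamma,h)+c(Q).\tag{13}$$

At $Q=P$ this shows that $\tilde M(\cdot,P)$ has a nondegenerate maximum at $\gamma_0$. The local maximum $M(\theta,Q)=\max_\zeta\tilde M(\theta,\zeta,Q)$ is therefore smooth and satisfies (S1).

Let $(\zeta_\theta,h_\theta)$ be the maximizer at $Q=P$. By the envelope theorem, the first kernel of $M(\theta,\cdot)-M(\theta_0,\cdot)$ at $P$ is a.s. $L(\theta,\zeta_\theta,h_\theta)$ minus its mean. Differentiating in $\theta$ gives $e\cdot\tilde\ell=\dot L(b,v)$, where $b$ has $\theta$-component $e$. Since $r^{(1)}=J^{-1/2}\tilde\ell$, (A4) implies (C).

**Step 4: the local solution is the global maximizer.** By (A3), w.o.p. $\hat\Lambda=\nu_{P_n}/\hat W$, where $\hat W=\Gamma(\gamma,\hat W,P_n)$. The function $\hat W$ lies in a fixed set $\mathcal W=\{W\ge1/C,\ \|W\|_{BV}\le C\}$, which we may take to contain $W_0$.

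By (U1) and (U3), $\bar\ell(\gamma,W,Q)\to\bar\ell(\gamma,W,P)$ uniformly in $\gamma$ and $W\in\mathcal W$. Put $\bar\ell_0=\bar\ell(\gamma_0,W_0,P)$. Then
$$\bar\ell(\gamma,W,P)=\bar\ell_0-\mathrm{KL}\big(P\,|\,P_{\gamma,\log(W_0/W)}\big).$$
Fix a small $\delta>0$. By Helly's theorem and (A2), there is $c>0$ such that, w.o.p., for all $\gamma$,
$$\bar\ell(\gamma,\hat W,P_n)>\bar\ell_0-c\ \Longrightarrow\ |\gamma-\gamma_0|+\nu_P|\hat W-W_0|<\delta .$$

In that case, the equation $\hat W=\Gamma$, together with (U1) and (11), gives $\|\hat W-W_0\|_\infty\le C\delta$. So $\hat W=W(\gamma,P_n)$ by Step 2. On the other hand, for $\gamma$ in a smaller ball,
$$\bar\ell(\gamma,\hat W,P_n)\ge\tilde M(\gamma,P_n)>\bar\ell_0-c/2\quad\text{w.o.p.}$$

These statements give (S3), and (S2) for unit weights. By Steps 2 and 3, the maximizer is a nondegenerate critical point in $\zeta$ and the jumps of $\Lambda$. Its continuation to nearby weights is thus the solution constructed above. This proves (S2).

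**Step 5: the entropy identity.** For $Q\in\mathcal Q$, formula (13) gives

$$\tfrac12|r(\theta_0,Q)|^2=\max_{\mathcal B}QL-\max_{\mathcal B\cap\{\theta=\theta_0\}}QL\le\mathrm{KL}(Q|P).\tag{14}$$

Indeed, $QL(\gamma,h)=\mathrm{KL}(Q|P)-\mathrm{KL}(Q|P_{\gamma,h})$, and the second maximum is at least $QL(\gamma_0,0)=0$. Hence $\mathcal E(\lambda)\le|\lambda|^2/2$.

For equality, we solve for $(\zeta,h)$ the equations
$$P_{\theta,\zeta,h}\,\dot L(b,v)=0\quad\text{for all }(b,v)\text{ with zero }\theta\text{-component}.$$
As a linear functional of $(b,v)$, the left side is represented by an element of $\mathbb R^{\dim\zeta}\times L^\infty(\Lambda_0)$. This element is a bounded linear function of $e^{L}\in L^\infty(P)$, so it is smooth in $(\theta,\zeta,h)$. It vanishes at $(\gamma_0,0)$, where its derivative in $(\zeta,h)$ is the invertible $(\zeta,h)$-block of $\mathcal I$. The implicit function theorem gives a smooth family of solutions $Q_\theta=P_{\theta,\zeta(\theta),h(\theta)}\in\mathcal Q$.

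For $Q=Q_\theta$, the first maximum in (14) is attained at the parameter of $Q_\theta$, and equals $\mathrm{KL}(Q_\theta|P)$. By concavity, the second is attained at the critical point $(\gamma_0,0)$, and equals $0$. So (14) is an equality.

Moreover $\hat\theta(Q_\theta)=\theta$. The map $\theta\mapsto r(\theta_0,Q_\theta)$ therefore has derivative $J^{1/2}$ at $\theta_0$, and takes every small value $\lambda$. At such a point, $\lambda\cdot r-\mathrm{KL}=|\lambda|^2/2$. ∎

## 7. Examples

In both examples $\Lambda_0$ is continuous, finite and nonzero, and $\Lambda(t)=\Lambda[0,t]$. Covariates are bounded. Censoring times are at most $\tau$ and are independent of the failure times given the covariates. They equal $\tau$ with conditional probability bounded away from zero. The parameter $\theta$ may be any subvector of $\gamma$.

### 7.1 Transformation models

Let the survival function given $Z$ be $\exp\{-G(e^{\gamma\cdot Z}\Lambda(t))\}$. Assume that $G\in C^\infty[0,\infty)$, $G(0)=0$, $G'>0$, $G''\le0$ and $(aG'(a))'>0$. The Cox model has $G(a)=a$, and the proportional odds model has $G(a)=\log(1+a)$.

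Let $Z=(U,Z')$ have nonsingular covariance. Assume that the conditional density of $U$ given $Z'$ is bounded away from zero on a ball. Assume also that either $Z'$ is absent or the true coefficient $\gamma_{0,U}$ of $U$ is nonzero.

**Proposition 9.** These models satisfy (A1)–(A4).

*Proof.* The measure $N_x$ has mass $\delta$ at $y$, and
$$g=e^{\gamma\cdot z}1\{t\le y\},\qquad\Psi=\delta\{\gamma\cdot z+\log G'(a)\}-G(a).$$
Since $\Psi_a<0$, the observations censored at $\tau$ bound $W_0$ below. This gives (A1).

*(A2).* The measure $P_{\gamma,h}$ is the law of the data under $(\gamma,e^h\Lambda_0)$. If it equals $P$, then $e^{\gamma\cdot Z}\Lambda=e^{\gamma_0\cdot Z}\Lambda_0$ a.s., which identifies both parameters. The score is
$$\dot L(b,v)=\delta\{v(y)+b\cdot z\}+\Big(\delta\frac{G''}{G'}-G'\Big)(a)\,e^{\gamma_0\cdot z}\int_0^y(v+b\cdot z)\,d\Lambda_0 .$$
At $(y,\delta)=(\tau,0)$ it equals $-aG'(a)(b\cdot z+\text{const})$. So a null score has $b=0$. Gronwall's inequality on $\{\delta=1\}$ then gives $v=0$.

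*(A4).* Take $\mu$ to be a small multiple of the law of $Z'$ times the following measure in $(y,\delta)$: $\Lambda_0$ on $\{\delta=1\}$, plus a unit mass at $(\tau,0)$. On $\{\delta=1\}$ we have $\nabla_u\dot L=b_U+O(\Lambda_0(y))$, which settles the case $b_U\ne0$. If $b_U=0$ and $b\ne0$, the gradient at $(\tau,0)$ is $-\gamma_{0,U}\,a(aG')'(b\cdot z+\text{const})$. This is not a.e. zero.

*(A3).* There are a.s. no tied failures. Removing mass away from the failure times $t_j$ does not decrease the likelihood. Let $n_1$ be the number of failures and $n_2$ the number censored at $\tau$. Both exceed $cn$ w.o.p.

Let $c_0=\inf e^{\gamma\cdot z}$ and $A=G(c_0\Lambda(\tau))$. Concavity of $G$ gives $\sum_jG'(c_0\Lambda(t_j))\Lambda\{t_j\}\le A/c_0$. By the arithmetic–geometric mean inequality,

$$\sum_i\ell(X_i;\gamma,\Lambda)+n_1\log n\le Cn+n_1\log A-n_2A.\tag{15}$$

At $\Lambda=\nu_{P_n}$ the left side is at least $-Cn$. Since $G(\infty)=\infty$, a maximizer exists, and its mass is bounded away from $0$ and $\infty$. The observations censored at $\tau$ then bound $W$ below. ∎

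The proportional odds likelihood in [5] also involves $\Lambda(y-)$. It is covered by giving $g$ the second coordinate $e^{\gamma\cdot z}1\{t<y\}$. The function $L$ and the bound (15) are unchanged.

### 7.2 The shared gamma frailty model

Consider clusters of a fixed size, with regression coefficient $\xi$ and unknown frailty variance $\sigma$ in a compact subset of $(0,\infty)$. Assume that $\xi_0\neq0$. Assume that $u=(z_j)_j$ has a density bounded away from zero on a ball, and that the censoring condition holds jointly for the whole cluster. With $\delta_+=\sum_j\delta_j$,
$$g=\sum_je^{\xi\cdot z_j}1\{t\le y_j\},\qquad\Psi=\sum_j\delta_j\,\xi\cdot z_j+\sum_{0\le i<\delta_+}\log(1+i\sigma)-(\delta_++\sigma^{-1})\log(1+\sigma a).$$

Conditions (A1) and (A3) follow as before. In (15), take $G(a)=\log(1+a)$ and $c_0=\inf\sigma e^{\xi\cdot z}$, and replace $n_2$ by $n_2/\sup\sigma$.

For (A2) and (A4), consider a cluster censored entirely at $\tau$. Its likelihood and score are real-analytic in $u$, so identities on the ball extend to all $u$. Put every $z_j=z$, and let $z$ run along rays on which $\xi_0\cdot z\to-\infty$.

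Equality of likelihoods forces $a/a_0\to1$, where $a_0$ is the true value of $a$. Hence $\xi=\xi_0$ and $a=a_0$, and then $\sigma=\sigma_0$. The marginal survival function now identifies $\Lambda$.

The score of such a cluster is
$$b_\sigma\{a^2/2+O(a^3)\}-\Big(b_\xi\cdot z+\frac{\int v\,d\Lambda_0}{\Lambda_0(\tau)}\Big)\frac a{1+\sigma_0a}.$$
Along the same rays, we see that it is constant in $z$ only if $b_\xi=0$, $\int v\,d\Lambda_0=0$ and $b_\sigma=0$. This gives (A4). Gronwall's inequality, applied to clusters with one failure and all other members censored at $\tau$, completes (A2).

Theorem 1 therefore applies to the regression coefficients and to the frailty variance.
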